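\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\proof{{\medskip\noindent {\bf Proof. }}}
\def\qed{{\hfill $\square$ \bigskip}}
\def\sL{{\cal L}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\tr{\mathop{\rm tr}}
\def\eps{\varepsilon}
\def\norm#1{\Vert #1 \Vert}

\begin{document}

\title{Stable non-uniqueness and a sharp test for uniqueness for martingale problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In $\R^d$, $d\geq 3$, non-uniqueness for elliptic martingale
problems is shown to be stable: it can be forced by inequalities between
three of the coefficients, so it survives every small perturbation.
Uniqueness is proved for measurable coefficients that degenerate in one
direction, under a Carleman condition that is best possible.
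\end{abstract}

\section{Introduction}

An operator singles out a stochastic process when its martingale problem
has exactly one solution. We consider
\begin{equation}\label{defL}
\sL f(x)=\sum_{i,j=1}^d a_{ij}(x)D_{ij}f(x),\qquad x\in\R^d,
\end{equation}
where $a$ is a bounded Borel function whose values are symmetric
nonnegative definite matrices. A solution started at $w$ is a law $\P$ on
continuous paths under which $X_0=w$ and $f(X_t)-\int_0^t\sL f(X_s)\,ds$
is a martingale for each $f\in C_b^2$. The problem is well posed if there
is exactly one solution for each $w$.

Stroock and Varadhan \cite{SV} proved well-posedness for continuous,
positive definite $a$. Bass and Perkins \cite{BP} gave a short proof for
H\"older or Dini continuous $a$, by showing that the norm of the difference
of two resolvents is at most half of itself. For uniformly elliptic but
discontinuous $a$, uniqueness is known when $d=2$ \cite{K1}, when $a$ is
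constant on finitely many polyhedra \cite{BPa}, when the discontinuities
have at most one cluster point \cite{CEF}, and when $a$ has vanishing mean
oscillation (see \cite{K3}). It is also known under the condition of Cordes
\cite{C,T}, which says that
\begin{equation}\label{cordes}
\eps(x)=\frac{(\tr a(x))^2}{\sum_{i,j}a_{ij}(x)^2}-(d-1)
\end{equation}
is bounded below by a positive constant; see \cite{Dok} for related results
on diffusions. Nadirashvili \cite{N} showed that uniform ellipticity alone
is not enough when $d\geq3$, and Safonov \cite{Sa} simplified the example.

In this paper we ask what can be decided from the size of the coefficients,
with no regularity at all. Perturbation arguments give uniqueness on sets
of coefficients that are open in the supremum norm, while \cite{N} and
\cite{Sa} construct particular coefficients. One might therefore hope that
uniqueness is typical, and that a small change of $a$, such as the addition
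of a little noise, will restore it. Our first theorem shows that this is
false.

The idea is as follows. Stack two media in thin layers normal to the $i$th
axis. Suppose the first moves only coordinates $j$ and $i$, with speeds in
the ratio $r_1$, and the second moves only $i$ and $k$, with speeds in the
ratio $r_2$. The stack then moves $j$ and $k$ with speeds in the ratio
$r_1r_2$. When this is repeated on ever smaller scales, an imbalance on a
tiny set is squared at each level, and bounded errors in the coefficients
cannot cancel it. Iterated homogenization is the source of non-uniqueness in
\cite{N} as well. We avoid homogenization theory by building a subsolution
and a supersolution through successive rank one splittings, a method
borrowed from convex integration \cite{MS,AFS}.

\begin{theorem}\label{main}
There are disjoint open sets $E_1,E_2,E_3\subset\R^3$, invariant under
integer translations and covering almost all of $\R^3$, with the following
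property. Let $d\geq3$, let $a$ be bounded and uniformly positive definite,
and suppose that for all distinct $l,m\in\{1,2,3\}$
\begin{equation}\label{fast}
a_{ll}(x)\geq 2000\,a_{mm}(x)\qquad\mbox{whenever }(x_1,x_2,x_3)\in E_l.
\end{equation}
Then uniqueness fails from every $w\in\R^d$. More precisely, with
$q(x)=(x_1^2-x_2^2)/2$, there are $c>0$ and solutions $\P^+,\P^-$ started
at $w$ such that
\begin{equation}\label{gap}
\E^+q(X_t)\geq q(w)+ct-1,\qquad \E^-q(X_t)\leq q(w)-ct+1,\qquad t\geq0.
\end{equation}
\end{theorem}

Write $e_l$ for the coordinate vectors. Given $C>1$, let
$a=I+2000\,C^2e_le_l^T$ on $E_l\times\R^{d-3}$ and $a=I$ elsewhere.
Uniqueness then fails for every $\widetilde a$ with
$C^{-1}a\leq\widetilde a\leq Ca$. So the well-posed uniformly elliptic
coefficients are not dense in the supremum norm. Likewise, let $e(x)=e_l$
on $E_l$ and $e(x)=0$ elsewhere, and let $W$ and $B$ be independent Brownian
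motions in $\R$ and $\R^3$. Uniqueness in law fails for
$$dX_t=e(X_t)\,dW_t+\sigma\,dB_t$$
for every $\sigma\in(0,1/45]$.

Theorem \ref{main} concerns one fast direction. A slow direction behaves
quite differently, and here even uniform ellipticity can be dropped. We
follow \cite{BP} in studying the difference of two resolvents, but our
contraction constant equals $1$. We work in $L^p$ with the weight
$|x-w|^{3-d}$, and let $p$ increase to $2$.

\begin{theorem}\label{uniq}
Let $d\geq3$. Suppose $a$ is bounded, $\tr a$ is bounded away from $0$, and
$\eps(x)>0$ for every $x$. If $K=1/\eps$ satisfies
\begin{equation}\label{carl}
\sum_{n=1}^\infty\frac{1}{\norm{K}_{L^n(U)}}=\infty
\end{equation}
for every ball $U$, then the martingale problem for $\sL$ is well posed.
\end{theorem}

Condition (\ref{carl}) is Carleman's condition on the moments of $K$. It
holds, for example, if $\exp(K/\log(e+K))$ is locally integrable. If $\nu$
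is any Borel unit vector field, $0<\delta(x)\leq1$, and
\begin{equation}\label{slow}
a=I-(1-\delta)\nu\nu^T,
\end{equation}
then
$\eps=\delta\,[2(d-1)-(d-2)\delta]/(d-1+\delta^2)\geq\delta$, so
$K\leq1/\delta$. Already for these operators (\ref{carl}) cannot be improved.

\begin{theorem}\label{sharp}
Let $d\geq3$ and let $1\leq\theta_1\leq\theta_2\leq\cdots$ satisfy
$\sum1/\theta_n<\infty$. There is an $a$ of the form (\ref{slow}) such that
$\norm{K}_{L^n(U)}\leq c(U)\theta_n$ for all $n$ and all balls $U$, and
uniqueness fails from every starting point.
\end{theorem}

Degeneracy through a scalar factor is treated in \cite{LT}, and estimates
for non-uniformly elliptic equations can be found in \cite{Dom,Bo}. Theorem
\ref{uniq} was suggested by David's theorem on the degenerate Beltrami
equation \cite{Da}. The use of $\eta\int h^{2-\eta}$ in its proof comes from
Iwaniec and Sbordone \cite{IS}, and growth conditions on $L^p$ norms appear
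in Yudovich \cite{Y}. Weighted inequalities like Proposition \ref{P2.3}(a)
go back to Cordes \cite{C}, and the mollification in Proposition \ref{P2.4}
is as in \cite{F}. The solutions in Theorem \ref{sharp} are relatives of
Walsh's Brownian motion \cite{W}.

We do not characterize the well-posed operators, and we do not know the
best constant in (\ref{fast}). By Theorem \ref{uniq} it is at least $4$.
Section 2 contains some estimates, and Sections 3, 4 and 5 prove the three
theorems. We write $c$ for positive constants that may vary from line to
line. For matrices, $\norm{M}$ is the operator norm,
$M:N=\sum M_{ij}N_{ij}$, and $|M|^2=M:M$.

\section{Some estimates}

Under any solution, $X$ is a martingale with
$d\langle X^i,X^j\rangle=2a_{ij}(X)\,dt$. Hence
$\E|X_t-X_s|^{2k}\leq c|t-s|^k$, where $c$ depends only on $k$, $d$ and the
bound on $a$. Solutions exist when $a$ is continuous
\cite[Section 6.1]{SV}. We begin with a standard fact.

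\begin{proposition}\label{P2.1}
Let $a_n$ be uniformly bounded with $a_n\to a$ a.e., and let $\P_n$ be a
solution for $a_n$ started at $w$. Suppose there is $p<\infty$ such that for
every ball $U$, every $t$, and every Borel $f$ vanishing off $U$,
\begin{equation}\label{kry}
\E_n\int_0^t|f(X_s)|\,ds\leq c(U,t)\norm{f}_{L^p}\qquad\mbox{for all }n.
\end{equation}
Then a subsequence of $\P_n$ converges weakly to a solution $\P$ for $a$.
Along it, $\E_nf(X_t)\to\E f(X_t)$ for continuous $f$ of polynomial growth.
\end{proposition}

\proof The moment bounds give tightness and the last assertion. The bound
(\ref{kry}) passes to a limit point $\P$ for continuous $f$, and hence for
Borel $f$. Let $u\in C_c^\infty(U)$ and choose $g\in C_c(U)$ with
$\norm{\sL u-g}_{L^p}<\delta$. Then $\norm{\sL_nu-g}_{L^p}<\delta$ for large
$n$, where $\sL_n$ has coefficients $a_n$. If $Y$ is a bounded continuous
function of the path up to time $s<t$, then
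$$\Big|\E_n\Big[Y\Big(u(X_t)-u(X_s)-\int_s^tg(X_r)\,dr\Big)\Big]\Big|
\leq c\delta .$$
Pass to the limit, replace $g$ by $\sL u$ at a further cost of $c\delta$, and
let $\delta\to0$. Approximation extends the martingale property to
$u\in C_b^2$. \qed

If the $a_n$ are uniformly positive definite, uniformly in $n$, then
(\ref{kry}) holds with $p=d$. This is Krylov's inequality
\cite[Chapter 2]{K2}. By mollifying we obtain two familiar consequences for
uniformly positive definite $a$. Solutions exist, and every solution
satisfies
\begin{equation}\label{ito}
\E u(X_t)-u(w)=\E\int_0^t\sL u(X_s)\,ds
\end{equation}
whenever $u\in C^1$ has bounded weak second derivatives.

The next proposition is a version of the basic step of convex integration.
It and Proposition \ref{P2.1} are all that Theorem \ref{main} requires.

\begin{proposition}\label{P2.2}
Let $V\subset\R^3$ be bounded and open, and let $l\in\{1,2,3\}$,
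$\theta\in(0,1)$ and $\eta>0$. There are disjoint open sets
$V',V''\subset V$ covering almost all of $V$, and
$\psi\in W^{2,\infty}(\R^3)$ vanishing off $V$, such that
$$|\psi|\leq\eta,\qquad
\norm{D^2\psi-(1_{V'}-\theta1_V)e_le_l^T}\leq\eta\ \mbox{ a.e.},\qquad
|V'|\leq(\theta+\eta)|V|.$$
\end{proposition}

\proof We construct $\psi_m\in W^{2,\infty}$ vanishing off $V$ and
$g_m:V\to[0,1]$. The function $g_m$ will be constant on each of countably
many disjoint open cubes covering almost all of $V$, and both $|\psi_m|$ and
$\norm{D^2\psi_m-(g_m-\theta)e_le_l^T}$ will be at most $(1-2^{-m})\eta$
a.e.\ on $V$. Start with $\psi_0=0$ and $g_0=\theta$.

Cubes on which $g_m$ is $0$ or $1$ are left alone. Let $Q$ be a cube on
which $g_m=\gamma\in(0,1)$. Take $\chi\in C_c^\infty(Q)$ with
$0\leq\chi\leq1$ and $\chi=1$ on a cube $Q'$ of half the volume. Let $F$ be
a $C^{1,1}$ function of period $1$ with $F''=1-\gamma$ on $(0,\gamma)$ and
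$F''=-\gamma$ on $(\gamma,1)$. Add $n^{-2}\chi(x)F(nx_l)$ to $\psi_m$. The
Hessian of this term is $\chi F''(nx_l)e_le_l^T+O(1/n)$. The function
$\widetilde g=\gamma+\chi F''(nx_l)$ takes values in $[0,1]$, is continuous
off finitely many planes, and is $0$ or $1$ on $Q'$. Cover almost all of $Q$
by disjoint small cubes that miss these planes and $\partial Q'$, and on
each let $g_{m+1}$ be the value of $\widetilde g$ at the center. If $n$ is
large and the cubes are small, the new errors are at most $2^{-m-1}\eta$.
Doing this in every such $Q$ defines $\psi_{m+1}$ and $g_{m+1}$.

The measure of $\{0<g_m<1\}$ is at most $2^{-m}|V|$. So $\psi_m$ converges
uniformly to some $\psi$, and $D^2\psi_m$ converges boundedly a.e. Let $V'$
be the union of the cubes on which some $g_m$ is $1$, and $V''$ the union of
those on which some $g_m$ is $0$. The bound on $|V'|$ follows from
$\int D_{ll}\psi=0$. \qed

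For the rest of this section $d\geq3$, $v(x)=|x|^{3-d}$ and
$\mu(dx)=v(x)\,dx$. Let $R=(1-\Delta)^{-1}$. It is convolution with a
radially decreasing probability density $r(x)\leq c|x|^{2-d}$ that decays
exponentially. Put $Tf=D^2Rf$.

\begin{proposition}\label{P2.3}
There is $c_1$ such that the following hold for all Schwartz functions $f$.

(a) $\norm{Tf}_{L^2(\mu)}\leq\norm{f}_{L^2(\mu)}$.

(b) If $0\leq\eta\leq1/2$ and $p'$ is conjugate to $p=2-\eta$, then
$\norm{Tf}_{L^{p'}(\mu)}\leq e^{c_1\eta}\norm{f}_{L^{p'}(\mu)}$.
\end{proposition}

\proof Let $u=Rf$ and $v_\kappa=(\kappa^2+|x|^2)^{(3-d)/2}$. Since
$$(\Delta u)^2-|D^2u|^2=\sum_{i,j}D_{ij}(D_iu\,D_ju)-\Delta|\nabla u|^2,$$
we have
$$\int\big((\Delta u)^2-|D^2u|^2\big)v_\kappa
=\int\nabla u^T\big(D^2v_\kappa-(\Delta v_\kappa)I\big)\nabla u.$$
With primes denoting radial derivatives, the matrix on the right has
eigenvalues $-(d-1)v_\kappa'/|x|$ and
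$$-v_\kappa''-(d-2)v_\kappa'/|x|
=(d-3)(d-1)\kappa^2(\kappa^2+|x|^2)^{-(d+1)/2}.$$
Both are nonnegative. Taking the trace gives $\Delta v_\kappa\leq0$. Therefore
$$\int f^2v_\kappa=\int\big(u^2+2|\nabla u|^2+(\Delta u)^2\big)v_\kappa
-\int u^2\Delta v_\kappa\geq\int|D^2u|^2v_\kappa.$$
Letting $\kappa\to0$ proves (a).

The Riesz transforms and the Hardy--Littlewood maximal operator are bounded
on $L^3(|x|^\alpha dx)$ for $-d<\alpha<2d$ \cite[Chapter V]{St}. Since
$D_{ij}R=D_{ij}\Delta^{-1}(R-1)$ and $|Rf|$ is dominated by the maximal
function, $T$ is bounded on $L^3(\mu)$. Now (b) follows from (a) by the
Riesz--Thorin theorem. \qed

\begin{proposition}\label{P2.4}
Suppose $a=I+\beta$, where $|\beta|^2=1-1/K$ and $1\leq K(x)<\infty$ for
every $x$. Let $\P$ be a solution started at $0$, and define the measure $G$
by $G(f)=\E\int_0^\infty e^{-t}f(X_t)\,dt$. Then $G$ has a density $g$, and
$$\int\frac{g^2}{Kv}\,dx\leq c_2,$$
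where $c_2$ depends only on $d$.
\end{proposition}

\proof For $u\in C^2$ with bounded second derivatives,
$G(u-\sL u)=u(0)$. Taking $u=Rf$ with $f$ a Schwartz function gives
\begin{equation}\label{res}
G(f)=Rf(0)+G(\beta:Tf).
\end{equation}
Next take $u=(\kappa^2+|x|^2)^{1/2}$. Because $|\beta|<1$, the $d-1$
smallest eigenvalues of $a$ have sum at least $d-1-\sqrt{d-1}>1/2$. So
$\sL u\geq1/(2u)$, while $G(\sL u)=G(u-\kappa)\leq G(|x|)\leq c$. Letting
$\kappa\to0$,
\begin{equation}\label{inv}
G(|x|^{-1})\leq c.
\end{equation}

Let $\rho_m$ be a smooth, radial, compactly supported approximate identity.
Put $G_m=G*\rho_m$, $B_m=(\beta G)*\rho_m$ and $r_m=r*\rho_m$. These are
bounded and have finite moments, so they lie in $L^2(dx/v)$. Applying
(\ref{res}) to $f*\rho_m$ gives $\int(G_m-r_m)f=\int B_m:Tf$. By Proposition
\ref{P2.3}(a) and duality, $\int(G_m-r_m)^2/v\leq\int|B_m|^2/v$. Hence
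$$\int\frac{G_m^2-|B_m|^2}{v}\leq2\int\frac{G_mr_m}{v}
\leq c\int\frac{G_m}{|x|}\leq c.$$
Here we used (\ref{inv}) and the fact that $|x|^{2-d}$ and $|x|^{-1}$ are
superharmonic, so that convolution with $\rho_m$ decreases them.

Let $F_m=(G/K)*\rho_m$. By Cauchy--Schwarz, $|B_m|^2\leq G_m(G_m-F_m)$, so
\begin{equation}\label{GF}
\int\frac{F_m^2}{v}\leq\int\frac{G_mF_m}{v}\leq c.
\end{equation}
Thus the measure $G/K$ is absolutely continuous away from $0$. As $K$ is
finite everywhere and $G(\{0\})=0$ by (\ref{inv}), $G$ has a density $g$.
Finally $G_mF_m\to g^2/K$ a.e., and we apply Fatou's lemma in (\ref{GF}). \qed

\begin{proposition}\label{P2.5}
Let $\pi$ be a finite measure and $K\geq1$. Suppose
$\int K^n\,d\pi\leq\theta_n^n$ for all $n$, where $\theta_n>0$ is
nondecreasing and $\sum1/\theta_n=\infty$. If $h\geq0$ and
$\int h^2K^{-1}\,d\pi<\infty$, then
$$\liminf_{\eta\downarrow0}\ \eta\int h^{2-\eta}\,d\pi=0.$$
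\end{proposition}

\proof For $j\geq1$ let $A_j=\{e^{j-1}<h\leq e^j\}$ and
$b_j=\int_{A_j}h^2K^{-1}\,d\pi$, so that $\sum b_j<\infty$. By Chebyshev's
inequality $\pi(K>\theta_me^{3j/m})\leq e^{-3j}$. Hence for every $m$
$$\int_{A_j}h^2\,d\pi\leq\theta_me^{3j/m}b_j+e^{-j}.$$
Let $n\geq8$ and $J_n=\int h^{2-4/n}\,d\pi$. Taking $m=j\wedge n$, we obtain
\begin{equation}\label{Jn}
J_n\leq c+c\sum_{j\leq n}\theta_jb_j+c\,\theta_n\sum_{j>n}e^{-j/n}b_j.
\end{equation}
If $\theta_n$ is bounded, so is $J_n$, and we are done.

Otherwise let $n$ run through the powers of $2$ that are at least $8$, and
put $\omega_n=1/\theta_n-1/\theta_{2n}$. For every $j$,
$$\sum_{n\geq j}\omega_n\leq1/\theta_j,\qquad
\sum_{n<j}\omega_n\theta_ne^{-j/n}\leq\sum_{n<j}e^{-j/n}\leq c.$$
So (\ref{Jn}) gives $\sum\omega_nJ_n<\infty$. On the other hand
$1/\theta_n=\sum_{n'\geq n}\omega_{n'}$, and therefore
$2\sum n\omega_n\geq\sum n/\theta_n=\infty$ by the condensation test.
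It follows that $\liminf J_n/n=0$. \qed

\section{Proof of Theorem \ref{main}}

In this section $H$ is a diagonal $3\times3$ matrix with entries
$H_1,H_2,H_3$. Call $H$ {\it $l$-positive} if
$$H_l\geq1/15,\qquad\sum_{m\neq l}|H_m|\leq1665\,H_l.$$
Suppose that $H$ is $l$-positive, that $M$ is symmetric with
$\norm{M-H}\leq1/400$, and that $a$ is a nonnegative definite matrix with
$a_{ll}\geq2000\,a_{mm}$ for $m\in\{1,2,3\}\setminus\{l\}$. Then
\begin{equation}\label{pos}
\sum_{i,j=1}^3a_{ij}M_{ij}\geq\frac{a_{ll}}{15}\Big(1-\frac{1665}{2000}\Big)
-\frac{a_{11}+a_{22}+a_{33}}{400}\geq\frac{a_{ll}}{200}.
\end{equation}

Let $(i,j,k)$ be a permutation of $(1,2,3)$. Say that $H$ has {\it type}
$(i,j,k)$ if $H_j>0>H_k$ and, with $s=s(H)=\sqrt{H_j|H_k|}$,
\begin{equation}\label{type}
s\geq1,\qquad s/3\leq H_j,\,|H_k|\leq3s,\qquad|H_i|\leq s/4.
\end{equation}
The middle condition says that the ratio of $H_j$ to $|H_k|$ lies in
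$[1/9,9]$. If $H$ has type $(i,j,k)$, then $H$ is $j$-positive and $-H$ is
$k$-positive.

A {\it cell} is an open subset of $(0,1)^3$ together with two diagonal
matrices $H^+$ and $H^-$. We construct cells and functions $u^+,u^-$ at the
same time. We start with $u^+=u^-=q$ and the single cell $(0,1)^3$, with
$H^+=H^-=D^2q$. This matrix has type $(3,1,2)$.

To {\it split} a cell $V$ in direction $l$ with proportion $\theta$, we
choose numbers $y^\pm,z^\pm$ with
$$\theta y^\pm+(1-\theta)z^\pm=H_l^\pm,$$
apply Proposition \ref{P2.2}, and add $(y^\pm-z^\pm)\psi$ to $u^\pm$. We
replace $V$ by the cells $V'$ and $V''$, whose matrices are $H^\pm$ with the
$l$th entry changed to $y^\pm$ and to $z^\pm$, respectively. The same sets
$V',V''$ serve for both signs. In the $n$th splitting that we perform, we
take $\eta\leq1/30$ so small that $|y^\pm-z^\pm|\eta\leq2^{-n}/400$. Then at
every stage
\begin{equation}\label{err}
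|u^\pm-q|\leq1/400,\qquad
\norm{D^2u^\pm-H^\pm}\leq1/400\ \mbox{ a.e.\ on each cell}.
\end{equation}

We are now ready to prove Theorem \ref{main}.

\proof Call a cell {\it live} if $H^+$ and $H^-$ have the same type. We show
how to divide a live cell into two live cells and four {\it finished} cells.
Each finished cell has a color $l$ for which both $H^+$ and $-H^-$ are
$l$-positive. Let the type of the live cell be $(i,j,k)$ and let
$s^\pm=s(H^\pm)$. The superscript is omitted in statements that hold for
both signs.

First split in direction $i$ with proportion $1/2$, taking $y=H_i-s$ and
$z=H_i+s$. In the first of the two new cells call the indices $j$ and $i$
active, and in the second call $i$ and $k$ active. In each cell the two
active entries have opposite signs, and the signs are the same for $H^+$ and
$H^-$. One active entry has absolute value in $[s/3,3s]$, and the other in
$[3s/4,5s/4]$. So the ratio of these absolute values lies in $[1/4,4]$ and
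their product is at least $s^2/4$. The inactive entry has absolute value at
most $3s$.

Take one of these two cells, with active indices $l$ and $l'$. Split it in
direction $l$ with proportion $1/30$, taking $z^+=s^+/15$ and
$z^-=-s^-/15$. Since the old $l$th entry has absolute value at least $s/3$,
$$y=30\Big(H_l-\frac{29}{30}z\Big)$$
is that entry multiplied by a factor in $[24,36]$. In $V''$ the other two
entries have absolute values summing to at most $6s$. So $H^+$ and $-H^-$
are $l$-positive there, and we declare $V''$ finished, of color $l$.

Split $V'$ in direction $l'$ in the same way, with proportion $1/30$ and the
same $z^\pm$. In the piece that receives $z^\pm$, the other two entries have
absolute values summing to at most $36\cdot3s+3s=1665\,(s/15)$. We declare
this piece finished, of color $l'$.

In the remaining piece both active entries have been multiplied by factors
in $[24,36]$. The ratio of their absolute values lies in $[1/6,6]$, and the
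geometric mean $s'$ of these absolute values is at least $12s$. The inactive
entry has absolute value at most $3s\leq s'/4$. So (\ref{type}) holds again,
and this cell is live. The two live cells produced in this way have total
measure at most $15^{-2}$ times that of the original cell.

Apply this division to every live cell, and repeat. Let $u_n^\pm$ be the
functions and $U_n$ the union of the $2^n$ live cells after $n$ rounds. The
sets $U_n$ decrease and $|U_n|\leq15^{-2n}$. Let $E_l$ be the union of all
finished cells of color $l$. Extend the cells, the sets $E_l$ and $U_n$, and
the functions $u_n^\pm-q$ periodically to $\R^3$. The $E_l$ are disjoint and
open, and they cover almost all of $\R^3$. We regard all these objects as
defined on $\R^d$ through the first three coordinates.

Now let $a$ satisfy (\ref{fast}) and $a\geq\Lambda I$, where
$0<\Lambda\leq1$. Off $U_n$ put $a_n^+=a_n^-=a$. On a live cell of round $n$
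with type $(i,j,k)$ put
$$a_n^+=I+1999\,e_je_j^T,\qquad a_n^-=I+1999\,e_ke_k^T.$$
Let $\sL_n^\pm$ be the corresponding operators. By (\ref{pos}) and
(\ref{err}), applied to the live cells of round $n$ and the cells finished
by then,
$$\sL_n^+u_n^+\geq\Lambda/200,\qquad
\sL_n^-u_n^-\leq-\Lambda/200\qquad\mbox{a.e.}$$
Let $\P_n^\pm$ be a solution for $\sL_n^\pm$ started at $w$. From
(\ref{ito}) and (\ref{err}),
$$\pm\big(\E_n^\pm q(X_t)-q(w)\big)\geq\Lambda t/200-1.$$
The $a_n^\pm$ are bounded and positive definite uniformly in $n$, and both
sequences converge to $a$ a.e. By Proposition \ref{P2.1}, subsequences of
$\P_n^+$ and $\P_n^-$ converge to solutions $\P^+$ and $\P^-$ for $\sL$, and
these satisfy (\ref{gap}). \qed

\section{Proof of Theorem \ref{uniq}}

Well-posedness is unchanged when $a$ is multiplied by a Borel function
bounded above and away from $0$ \cite[Section 6.5]{SV}. We multiply by
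$\gamma=\tr a/|a|^2$ and note that $|\gamma a-I|^2=1-\eps$. By the
localization theorem \cite[Theorem 6.6.1]{SV}, it suffices to prove
well-posedness after the coefficients have been replaced by $I$ outside an
arbitrary ball $U$. So we may assume
$$a=I+\beta,\qquad|\beta|^2=1-1/K,$$
where $K$ is finite everywhere, equals $1$ off $U$, and satisfies
(\ref{carl}). In particular $K\in L^n(U)$ for all $n$. By translation we may
take $w=0$. Note that $v\in L^{d/(d-1)}_{\rm loc}$.

\proof For existence let $a_m=a*\rho_m$ and define $K_m$ by
$|a_m-I|^2=1-1/K_m$. Jensen's inequality gives
$1/K_m\geq(1/K)*\rho_m\geq1/(K*\rho_m)$. Let $\P_m$ be a solution for $a_m$.
If $f$ vanishes off a ball $U'$, Proposition \ref{P2.4} and H\"older's
inequality give
$$\E_m\int_0^\infty e^{-t}|f(X_t)|\,dt
\leq\Big(c_2\int f^2K_mv\Big)^{1/2}
\leq c\,\norm{K*\rho_m}_{L^{2d}(U')}^{1/2}\norm{f}_{L^{4d}}.$$
So (\ref{kry}) holds, and Proposition \ref{P2.1} provides a solution.

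For uniqueness let $\P_1,\P_2$ be solutions started at $0$, with densities
$g_1,g_2$ as in Proposition \ref{P2.4}. Put $g=g_1-g_2$ and $h=|g|/v$. Then
$$\int h\,d\mu\leq2,\qquad\int h^2K^{-1}\,d\mu\leq4c_2.$$
By H\"older's inequality
$$\int_UK^n\,d\mu\leq c\,\norm{K}_{L^{dn}(U)}^n.$$
The $L^n$ norms of $K$ for normalized Lebesgue measure on $U$ increase with
$n$ and are comparable to $\norm{K}_{L^n(U)}$. So (\ref{carl}) shows that the
restriction of $\mu$ to $U$ satisfies the hypothesis of Proposition
\ref{P2.5}. Off $U$ we have $h^p\leq h+h^2K^{-1}$ for $1\leq p\leq2$. Using
H\"older's inequality once more on $U$, we conclude that $h\in L^p(\mu)$ for
$1\leq p<2$, and that
\begin{equation}\label{small}
\liminf_{\eta\downarrow0}\ \eta\int h^{2-\eta}\,d\mu=0.
\end{equation}

Subtracting the two versions of (\ref{res}) gives
$$\int f\,\frac gv\,d\mu=\int(\beta:Tf)\,\frac gv\,d\mu$$
for all Schwartz functions $f$. Let $0<\eta\leq1/2$ and $p=2-\eta$. By
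Proposition \ref{P2.3}(b) and duality,
\begin{equation}\label{contr}
\norm{h}_{L^p(\mu)}\leq e^{c_1\eta}\norm{\,|\beta|h\,}_{L^p(\mu)}.
\end{equation}
Since $|\beta|^p\leq|\beta|\leq1-1/(2K)$, raising (\ref{contr}) to the power
$p$ and rearranging yields
$$\int h^{2-\eta}K^{-1}\,d\mu
\leq2(1-e^{-2c_1\eta})\int h^{2-\eta}\,d\mu
\leq4c_1\eta\int h^{2-\eta}\,d\mu.$$
By (\ref{small}) and Fatou's lemma, $\int h^2K^{-1}\,d\mu=0$. Thus
$g_1=g_2$.

For $\lambda>0$ the process $\sqrt\lambda X_{t/\lambda}$ solves the problem
for $a(\cdot/\sqrt\lambda)$, which satisfies the same hypotheses. Hence for
bounded continuous $f$ the continuous functions $\E_1f(X_t)$ and
$\E_2f(X_t)$ have the same Laplace transform, and so are equal. As the
starting point was arbitrary, uniqueness of the one-dimensional
distributions implies uniqueness of the law \cite[Section 6.2]{SV}. \qed

When $K$ is bounded, (\ref{contr}) with $\eta=0$ gives $h=0$ at once, and
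Propositions \ref{P2.3}(b) and \ref{P2.5} are not needed. A continuous
positive definite $a$ is locally in this case after a linear change of
variables. So the argument also reaches the time-homogeneous
Stroock--Varadhan theorem, which the method of \cite{BP} does not, and it
does so without singular integrals.

\section{Proof of Theorem \ref{sharp}}

Define $\delta(r)=\sup_nr^{1/n}/\theta_n$ for $0<r\leq1$ and
$\delta(r)=\delta(1)/r$ for $r\geq1$. Then $0<\delta\leq1$, and $\delta$ is
locally Lipschitz on $(0,\infty)$. Grouping the $n$ into dyadic blocks,
$$\int_0^1\frac{\delta(r)}r\,dr\leq\sum_{m\geq0}\frac{2^{m+1}}{\theta_{2^m}}
<\infty.$$
Hence $\int_0^\infty\delta(r)r^{-1}\,dr<\infty$.

Let $(r,\vartheta)$ be polar coordinates for $(x_1,x_2)$. For $r>0$ define
$a$ by (\ref{slow}) with $\delta=\delta(r)$ and
$\nu=(-\sin\vartheta,\cos\vartheta,0,\ldots,0)$. For $r=0$ put $a=I$. Since
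$K\leq\theta_nr^{-1/n}$ for $0<r\leq1$ and $1/r$ is locally integrable,
$\norm{K}_{L^n(U)}\leq c(U)\theta_n$.

\proof The last $d-2$ coordinates can be taken to be independent Brownian
motions, so we work in the plane. There, off the origin,
$$\sL=\partial_r^2+\delta(r)\big(r^{-1}\partial_r
+r^{-2}\partial_\vartheta^2\big).$$
For $m=0,2$ let $\phi_m$ solve
$$\phi''+\delta r^{-1}\phi'=m^2\delta r^{-2}\phi,\qquad
\phi(0)=0,\quad\phi'(0)=1.$$
After one integration this is a Volterra equation for $\phi'$ in the space
of bounded continuous functions. Because $\delta(r)/r$ is integrable, Picard
iteration gives a solution with $\phi_m'$ bounded. Moreover
$\phi_m'(r)\exp(\int_0^r\delta(s)s^{-1}\,ds)$ is nondecreasing, so
$\phi_m'\geq c$. The functions $u_0=\phi_0(r)$ and
$u_2=\phi_2(r)\cos2\vartheta$ are therefore Lipschitz, they are annihilated
by $\sL$ off the origin, and $u_0\geq cr$.

For $\rho>0$ define a process $X^\rho$ started at $w$ as follows. Away from
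the origin it follows the It\^o equation with the locally Lipschitz
coefficient $\sqrt{2a}$, until it hits $0$. From $0$ it moves along the
$x_1$ axis as $\sqrt2$ times a Brownian motion until it reaches
$\pm\rho e_1$. It then follows the It\^o equation until it hits $0$ again,
and so on. The durations of the phases on the axis are i.i.d.\ and positive,
so $X^\rho$ is defined for all time.

The process $X^\rho$ is a continuous martingale. Its diffusion matrix has
trace in $[1,2]$ and equals $a(X^\rho)$ when $|X^\rho|>\rho$. It\^o's formula
for $(\kappa^2+|x|^2)^{3/4}$, with $\kappa\to0$, gives
$$\E\int_0^t|X_s^\rho|^{-1/2}\,ds\leq c(t,w).$$
So the time spent near $0$ is small uniformly in $\rho$. The laws of the
$X^\rho$ are tight and $a$ is continuous off $0$. Hence any limit point
$\P^1$ as $\rho\to0$ is a solution for $\sL$.

Let $h_\rho=u_2-(\phi_2(\rho)/\phi_0(\rho))u_0$. This function vanishes at
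$0$ and at $\pm\rho e_1$. So the process that equals $h_\rho(X^\rho)$ during
the It\^o phases and $0$ during the phases on the axis is a martingale.
During the latter phases $|h_\rho(X^\rho)|\leq c\rho$. Therefore
$|\E h_\rho(X_t^\rho)-h_\rho(w)|\leq c\rho$. Since
$\phi_2(\rho)/\phi_0(\rho)\to1$,
$$\E^1(u_2-u_0)(X_t)=(u_2-u_0)(w).$$
The same construction with the $x_2$ axis gives a solution $\P^2$ with
$$\E^2(u_2+u_0)(X_t)=(u_2+u_0)(w).$$
If $\P^1=\P^2$, then $\E^1u_0(X_t)=u_0(w)$ for all $t$. But
$\E^1|X_t-w|^2\geq2t$ and $\E^1|X_t-w|^4\leq ct^2$, so H\"older's inequality
shows that $\E^1|X_t|\to\infty$. This contradicts $u_0\geq cr$. \qed

\end{document}
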